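\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newcommand{\wt}{\widetilde}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\Rate}{\operatorname{Rate}}
\newcommand{\pd}{\operatorname{pd}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\HH}{\operatorname{H}}
\newcommand{\CE}{\operatorname{C}}
\newcommand{\ext}{{\textstyle\bigwedge}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cO}{{\mathcal O}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mtheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
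\newtheorem{chunk}[theorem]{}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{theorem}

\begin{document}

\title[Syzygies of Koszul algebras are not subadditive]
{Syzygies of commutative Koszul algebras\\ are not subadditive}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a quotient $R$ of a Koszul algebra we bound the maximal shifts $t_i$ in
the resolution of $R$ in terms of earlier shifts and the rate of $R$, in all
characteristics. For Cohen--Macaulay Koszul algebras this gives
$t_{a+b}\le t_a+t_b+1$. Equality occurs over every field, even for Artinian
Gorenstein algebras, which disproves the subadditivity conjecture of Avramov,
Conca, and Iyengar. In characteristic zero we describe all possible initial
segments $(t_1,\dots,t_m)$ through the cohomology of Lie superalgebras.
\end{abstract}

\maketitle

Let $K$ be a field and $Q\to R$ a surjection of commutative standard graded
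$K$-algebras, with residue field $k$. The growth of degrees in the minimal
resolutions of a graded $Q$-module $M$, and of $k$ over $R$, is measured by
\[
t_i^Q(M)=\sup\{j\mid\Tor_i^Q(M,k)_j\ne0\}
\quad\text{and}\quad
\Rate R=\sup_{i\ge1}\frac{t^R_{i+1}(k)-1}{i}\,.
\]
The algebra $R$ is \emph{Koszul} if $t_i^R(k)\le i$ for all $i$. We write
$\wt R$ for the symmetric algebra on $R_1$ and set $t_i(R)=t_i^{\wt R}(R)$.
Condition $N_q$ means $t_i(R)\le i+1$ for $i\le q$.

Avramov, Conca, and Iyengar \cite{ACI1} proved $t_i^Q(R)\le(\Rate R+1)\cdot i$
when $Q$ is Koszul and $Q_1=R_1$. In \cite{ACI2} they conjectured that for
Koszul algebras the resulting bound $t_i(R)\le2i$ is a consequence of
\emph{subadditivity}:
\[
t_{a+b}(R)\le t_a(R)+t_b(R)\quad\text{for } a,b\ge1
\text{ with } a+b\le\pd_{\wt R}R\,.
\]
We sharpen the first result and disprove the conjecture.

The statement involves Lie superalgebras $\fg=\bigoplus_{j\ge1}\fg_j$, always
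with components of finite rank and with parity given by the degree. Call $\fg$
\emph{admissible} if $\fg\ne0$, $\fg_1=0$, and the total cohomology
$\HH^*(\fg)=\HH^*(\fg;K)$ has finite rank. With $\HH^p(\fg)_j$ denoting the
dual of $\HH_p(\fg)_j$, set
\[
\rho_i(\fg)=\max\big(\{1\}\cup
\{p\mid \HH^p(\fg)_j\ne0\text{ for some } j\le i+p\}\big)\,.
\]

\begin{mtheorem}
Let $Q$ be a Koszul algebra and $R=Q/J$ with $0\ne J\subseteq(Q_+)^2$. Set
$c=\Rate R$ and $r_i=\max_{0\le h\le i}\{t_h^Q(R)-ch\}$.
\begin{enumerate}[\rm(1)]
\item For all $a,b\ge1$ one has
\[
r_a\le r_{a-1}+1\quad\text{and}\quad
r_{a+b}\le\max\{r_a+r_b\,,\ r_{a-1}+r_{b-1}+1\}\,.
\]
\item If $R$ is Koszul and Cohen--Macaulay and $a+b\le\pd_{\wt R}R$, then
\[
t_{a+b}(R)\le t_a(R)+t_b(R)+1\,.
\]
Some Artinian Gorenstein Koszul $K$-algebra attains equality whenever
$a=b\ge3$ and, if $K$ has characteristic $0$, whenever $a,b\ge3$.
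\item If $R$ is Koszul and satisfies $N_q$ with $q\ge1$, then
\[
t_i(R)\le i+\Big\lfloor\frac i{q+1}\Big\rfloor+\Big\lceil\frac i{q+1}\Big\rceil\,.
\]
When $q$ is odd and $q+1$ divides $i$, some Artinian Gorenstein Koszul
$K$-algebra satisfying $N_q$ attains equality.
\item If $K$ has characteristic $0$, then the following conditions on integers
$\tau_1,\dots,\tau_m$ are equivalent:
\begin{enumerate}[\rm(i)]
\item Some Cohen--Macaulay Koszul algebra has $t_i=\tau_i$ for $1\le i\le m$.
\item Some Artinian Gorenstein Koszul algebra has $t_i=\tau_i$ for $1\le i\le m$.
\item Some admissible $\fg$ has $i+\rho_i(\fg)=\tau_i$ for $1\le i\le m$.
\end{enumerate}
\end{enumerate}
\end{mtheorem}

An explicit Koszul algebra in $42$ variables with $t_3=4$ and $t_6=9$ is given
in Example \ref{ex:42}. Subadditivity would imply
$t_i(R)\le i+\lceil i/q\rceil$ under $N_q$, so by (3) the error in that
prediction can grow linearly with $i$.

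Part (1) contains the upper bound of \cite{ACI1}; see Corollary
\ref{cor:slope}. For $Q=\wt R$ and $c=1$, the inequalities in (1), (2), and
(3) were obtained in \cite{ACI2} under restrictions on the characteristic.
Without such restrictions, one-step estimates and a weaker bound under $N_q$
are due to da Silva, Hassanzadeh, and Simis \cite[2.6, 2.7]{SHS}.
Subadditivity holds for monomial ideals \cite{ABHMW}, and at the last step of
the resolution of an Artinian algebra \cite{EHU}. McCullough and Seceleanu
\cite{MS} showed that it fails for certain quadratic Gorenstein algebras, but
these are not Koszul. We know of no earlier Koszul counterexample.

The proof is assembled in Section \ref{sec:koszul} from four pieces. The
inequalities come from Section \ref{sec:partial}. Section \ref{sec:explicit}
constructs examples over every field, and Section \ref{sec:lie} gives a
general construction in characteristic zero. Section \ref{sec:gor} converts
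any example into an Artinian Gorenstein one.

Below, modules are graded and finitely generated. A bidegree $(i,j)$ lists the
homological degree first and the internal degree second. An element of that
bidegree is said to lie in \emph{row} $j-i$.

\section{Partial regularities}
\label{sec:partial}

The restrictions on the characteristic in \cite{ACI2} come from a splitting of
modules of Koszul cycles. Here we split a truncation of the whole complex
instead, which requires no denominators.

\begin{proposition}
\label{prop:trunc}
Let $Q\to R$ be a surjection and set $t_i=t_i^Q(R)$. For $n\ge a\ge1$ put
\[
\theta_{a,n}=\max_{0\le h<a}\{t_n^Q(k)\,,\ t_h+t^R_{n+1-h}(k)\}\,.
\]
Then $t_a\le\theta_{a,a}$ holds, and for $b\ge1$ one has
\[
t_{a+b}\le\max_{0\le l<b}\{t_a+t_b\,,\ \theta_{a,a+b-l}+t_l\}\,.
\]
\end{proposition}

\begin{proof}
Let $F$ be a Tate resolution of $k$ over $Q$, see \cite[\S6]{Av}, and set
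$E=R\otimes_QF$. This is a DG algebra of free $R$-modules, and
$H_i=\HH_i(E)=\Tor^Q_i(R,k)$ is annihilated by $R_+$. Consider the DG ideal
\[
E'=\quad\cdots\to E_{a+2}\to E_{a+1}\to\operatorname{Z}_a(E)\to0\,.
\]
Its homology is $H_{\ge a}$, and that of $E/E'$ is $H_{<a}$.

Let $G\to E'$ be a minimal free resolution over $R$. Thus
$G_n\cong R\otimes_KT_n$ with $T_n=\Tor^R_n(E',k)$; one has $T_n=0$ for $n<a$
and $T_a\cong H_a$. There are exact sequences
\[
\Tor^R_{n+1}(E/E',k)\to T_n\to\Tor^R_n(E,k)=\Tor^Q_n(k,k)\,.
\]
The space on the left is a subquotient of
$\bigoplus_{h<a}H_h\otimes_K\Tor^R_{n+1-h}(k,k)$. Hence $T_n$ vanishes in
degrees above $\theta_{a,n}$. For $n=a$ this is the first assertion.

The product $E'\otimes_RE\to E'$ is split by $e\mapsto e\otimes1$, and
$G\otimes_RE\to E'\otimes_RE$ is a quasi-isomorphism. Therefore $H_{a+b}$ is a
quotient of $\HH_{a+b}(G\otimes_RE)$. Filtering by the subcomplexes
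$G_{\le n}\otimes_RE$ exhibits the latter as a subquotient of
\[
(H_a\otimes_KH_b)\oplus\bigoplus_{0\le l<b}T_{a+b-l}\otimes_KH_l\,.
\]
The second assertion follows.
\end{proof}

\begin{theorem}
\label{thm:ineq}
With the hypotheses and notation of the Main Theorem, for $a,b\ge1$ one has
$r_a\le r_{a-1}+1$ and $r_{a+b}\le\max\{r_a+r_b\,,\,r_{a-1}+r_{b-1}+1\}$.
\end{theorem}

\begin{proof}
The sequence $(r_i)$ is non-decreasing with $r_0=0$. One has $c\ge1$, and $c$
is finite by \cite[1.3]{ACI1}. The inequalities $t_n^Q(k)\le cn$ and
$t^R_{n+1-h}(k)\le c(n-h)+1$, for $h<n$, give
$\theta_{a,n}\le cn+r_{a-1}+1$. Proposition \ref{prop:trunc} now yields
$r_a\le r_{a-1}+1$ and
\[
t^Q_{a+b}(R)-c(a+b)\le\max\{r_a+r_b\,,\ r_{a-1}+r_{b-1}+1\}\,.
\]
Every $h$ with $2\le h\le a+b$ has the form $a'+b'$ with $1\le a'\le a$ and
$1\le b'\le b$, so the same number bounds $t_h^Q(R)-ch$. For $h\le1$ this is
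clear.
\end{proof}

\begin{corollary}
\label{cor:slope}
If $i=n(q+1)+l$ with $0\le l\le q$, then
\[
t_i^Q(R)\le ci+n(r_q+1)+r_l\,.
\]
In particular $t_i^Q(R)\le(c+1)i$, and equality forces $t_h^Q(R)=(c+1)h$ for
all $h\le i$.
\end{corollary}

\begin{proof}
The theorem with $a=q+1$ gives $r_{q+1+b}\le r_q+1+r_b$ for $b\ge0$; iterate.
The case $q=0$ reads $t_i^Q(R)\le(c+1)i$. If equality holds, then $r_i=i$, so
$r_h\le r_{h-1}+1$ forces $r_h=h$ for all $h\le i$.
\end{proof}

The rest of the paper concerns resolutions over polynomial rings.

\begin{chunk}
\label{ch:reg}
Let $P\subseteq S=P[Z]$ be standard graded polynomial rings and $M$ an
$S$-module. Filtering the Koszul complex by exterior degree in $Z$ gives a
spectral sequence
\begin{equation}
\label{eq:ss}
\Tor^P(M,k)\otimes_K\ext(KZ)\implies\Tor^S(M,k)\,,
\end{equation}
where $Z$ has bidegree $(1,1)$. The two sides are isomorphic when $ZM=0$.
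Thus, for a module $M$ over an algebra $R$, the \emph{partial regularity}
\[
\reg_iM=\max_{h\le i}\{t_h^S(M)-h\}
\]
is the same for all standard graded polynomial rings $S$ mapping onto $R$.

If $R$ is Cohen--Macaulay, then the dual of its minimal resolution over
$\wt R$ is again a minimal resolution, so the numbers $t_i(R)$ increase
strictly. Hence
\begin{equation}
\label{eq:cm}
t_i(R)=i+\reg_iR\quad\text{for}\quad 0\le i\le\pd_{\wt R}R\,.
\end{equation}
\end{chunk}

\section{Algebras of inverse monomials}
\label{sec:explicit}

In this section we fix integers $1\le e_1\le\dots\le e_n$ and build a Koszul
algebra in whose Betti table row $p$ starts in column $e_1+\dots+e_p$, for
$2\le p\le n$.

\begin{chunk}
\label{ch:construction}
Choose disjoint sets of indeterminates $Y_1,\dots,Y_n$ with $|Y_l|=e_l$. Let
$Y$ be their union and set $P=K[Y]$. For $\sigma\subseteq\{1,\dots,n\}$ put
$Y_\sigma=\bigcup_{l\in\sigma}Y_l$ and $e_\sigma=|Y_\sigma|$.

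Let $K[Y_l^{-1}]$ be the $K[Y_l]$-module of inverse polynomials, in which a
monomial with a positive exponent equals zero. Form the tensor product of
trivial extensions
\[
\bigotimes_{l=1}^n\big(K[Y_l]\ltimes u_lK[Y_l^{-1}]\big)
\quad\text{with}\quad\deg u_l=1\,.
\]
It has a basis of monomials $u_\sigma v^{-1}w$, where
$u_\sigma=\prod_{l\in\sigma}u_l$, and $v$ and $w$ are monomials in $Y_\sigma$
and in $Y\smallsetminus Y_\sigma$, respectively. For $\sigma\ne\varnothing$
let $M_\sigma$ be the span of those with $\deg v<|\sigma|$, and set
$M_\varnothing=P$. The product $M_\sigma M_\tau$ lies in $M_{\sigma\cup\tau}$
if $\sigma\cap\tau=\varnothing$, and is zero otherwise. Thus
\[
R(e_1,\dots,e_n)=\bigoplus_\sigma M_\sigma
\]
is a subalgebra. It is standard graded, and a basis in degree one is
$Y\cup Z$, where
\[
Z=\{u_\sigma v^{-1}\mid\sigma\ne\varnothing\text{ and }\deg v=|\sigma|-1\}\,.
\]
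It also has a $\mathbb Z^n$-grading, the \emph{$u$-degree}, in which
$M_\sigma$ has degree $\sigma$.
\end{chunk}

\begin{theorem}
\label{thm:explicit}
The algebra $R=R(e_1,\dots,e_n)$ is Koszul, and for $i\ge1$ one has
\[
\reg_iR=\max\big(\{1\}\cup\{p\le n\mid e_1+\dots+e_p\le i\}\big)\,.
\]
\end{theorem}

\begin{proof}
Let $E$ be the Koszul complex of $R$ on $Y$. We first compute the algebra
\[
H=\HH(E)=\bigoplus_\sigma\Tor^P(M_\sigma,k)\,.
\]

For $\sigma\ne\varnothing$ set $N=K[Y_\sigma]/(Y_\sigma)^{|\sigma|}$. Then
$M_\sigma\cong N^\vee(-|\sigma|)\otimes_KK[Y\smallsetminus Y_\sigma]$, where
$N^\vee$ is the graded $K$-dual. For $i\ge1$ the $i$th syzygies of $N$ over
$K[Y_\sigma]$ have degree $i+|\sigma|-1$. Self-duality of the Koszul complex
gives
\[
\Tor^{K[Y_\sigma]}_i(N^\vee,k)_j\cong
\big(\Tor^{K[Y_\sigma]}_{e_\sigma-i}(N,k)_{e_\sigma-j}\big)^*\,.
\]
Consequently $\Tor^P_i(M_\sigma,k)$ lies in row $1$ for $i<e_\sigma$, and is
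zero for $i>e_\sigma$. For $i=e_\sigma$ it has rank one and lies in row
$|\sigma|$; it is spanned by the class $\alpha_\sigma$ of the cycle
$u_\sigma\otimes\bigwedge_{y\in Y_\sigma}y$. Set $\alpha_\varnothing=1$ and
\[
\Lambda=\bigoplus_\sigma K\alpha_\sigma\,,\qquad
C=\bigoplus_{\sigma\ne\varnothing}\,\bigoplus_{i<e_\sigma}\Tor^P_i(M_\sigma,k)\,,
\quad\text{so that}\quad H=\Lambda\oplus C\,.
\]

One has $\alpha_\sigma\alpha_\tau=\pm\alpha_{\sigma\cup\tau}$ for disjoint
$\sigma$ and $\tau$, and $\alpha_\sigma\alpha_\tau=0$ otherwise. Moreover,
$C\cdot H_+=0$. Indeed, take $x\in\Tor_i^P(M_\sigma,k)$ with $i<e_\sigma$ and
$x'\in\Tor_{i'}^P(M_\tau,k)$, where $\sigma$ and $\tau$ are non-empty and
disjoint. Then $xx'$ lies in a row $\ge2$ of
$\Tor^P_{i+i'}(M_{\sigma\cup\tau},k)$. As $i+i'<e_{\sigma\cup\tau}$, it is zero.

Grade $H$ by rows. We have shown that it is generated in row $1$, and is the
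quotient of a skew polynomial ring by monomials of degree two. Such an algebra
has a PBW basis, so it is Koszul; see \cite[Ch.\,4]{PP}. Thus
$\Tor^H_p(k,k)_{i,j}=0$ unless $j-i=p$. The Eilenberg--Moore spectral sequence
\[
\Tor^H_p(k,k)_{i,j}\implies\Tor^E_{p+i}(k,k)_j
\]
shows that $\Tor^E(k,k)$ lies in row $0$. One has
$\Tor^R(k,k)\cong\Tor^E(k\otimes_RE,k)$, and the DG $E$-module
$k\otimes_RE=\ext(KY)$ has a finite filtration whose subquotients are copies
of $k$ in row $0$. Hence $\Tor^R(k,k)$ lies in row $0$; that is, $R$ is Koszul.

Now apply \eqref{eq:ss} to $\wt R=P[Z]$. For $p\ge2$, row $p$ of
$H\otimes_K\ext(KZ)$ is $\bigoplus_{|\sigma|=p}\alpha_\sigma\otimes\ext(KZ)$.
It vanishes for $p>n$, and in homological degrees below $e_1+\dots+e_p$. This
proves that $\reg_iR$ is at most the stated value.

For the converse, consider the part of $H\otimes_K\ext(KZ)$ of $u$-degree
$\sigma$. Elements of $\Tor^P(M_\tau,k)$ have internal degree at most
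$e_\tau+|\tau|$, with equality only for multiples of $\alpha_\tau$. Elements
of $\ext(KZ)$ of $u$-degree $\sigma\smallsetminus\tau$ have internal degree at
most $|\sigma|-|\tau|$. So the component of internal degree
$e_\sigma+|\sigma|$ is spanned by $\alpha_\sigma\otimes1$, which therefore
survives in the spectral sequence. Taking $\sigma=\{1,\dots,p\}$ gives a
non-zero class in row $p$ and homological degree $e_1+\dots+e_p$. Finally,
$\reg_1R\ge1$ because $u_1^2=0$.
\end{proof}

\section{Lie superalgebras}
\label{sec:lie}

In this section $K$ has characteristic $0$. We first recall the dictionary
between Koszul algebras and Lie superalgebras.

\begin{chunk}
\label{ch:ce}
The Chevalley--Eilenberg algebra $\CE(L)$ of a Lie superalgebra $L$ is the
free graded-commutative algebra on $\bigoplus_jL_j^*$, with $L_j^*$ in
bidegree $(j-1,j)$ and differential dual to the bracket. Words of length $p$
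lie in row $p$, so $\HH_i(\CE(L))_{i+p}=\HH^p(L)_{i+p}$.

Suppose that $\HH_i(\CE(L))=0$ for $i>0$, and set $R=\HH_0(\CE(L))$. Then
$\CE(L)$ is a minimal model of $R$ over $\wt R=\Sym(L_1^*)$, with all
variables in row $1$. The variables of a minimal model, shifted by one in
homological degree, generate $\Tor^R(k,k)$ freely as an algebra with divided
powers; see \cite[7.2.6]{Av} and \cite[\S3]{ACI1}. Thus $R$ is Koszul. As
$k\otimes_{\wt R}\CE(L)=\CE(L_{\ge2})$, we get
\begin{equation}
\label{eq:lie}
\Tor_i^{\wt R}(R,k)_{i+p}\cong\HH^p(L_{\ge2})_{i+p}\,.
\end{equation}
Every Koszul algebra arises in this way. Indeed, by the same result the
variables of its minimal model lie in row $1$, which forces the differential
to be quadratic.
\end{chunk}

Blumer \cite[2.14]{Bl} embeds finitely presented graded Lie algebras into
quadratic ones by means of HNN extensions. The embedding below is built
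differently, in order to control all of the cohomology.

\begin{theorem}
\label{thm:lie}
For each admissible $\fg$ there are a Koszul algebra $R$ and a vector space
$Z$ of finite rank, placed in bidegree $(1,1)$, such that for every $p\ge2$
row $p$ of $\Tor^{\wt R}(R,k)$ is isomorphic to
$\HH^p(\fg)\otimes_K\ext(Z)$. In particular, $\reg_iR=\rho_i(\fg)$ for $i\ge1$.
\end{theorem}

\begin{proof}
Choose $m$ with $\HH^*(\fg)_j=0$ for $j>m$. Let $W$ be the abelian Lie
superalgebra of rank $m$ concentrated in degree $1$; its enveloping algebra is
$\ext W$.

We construct Lie superalgebras
$\fg=\fa^0\subseteq\fa^1\subseteq\dots\subseteq\fa^m$ with a second grading,
called \emph{level}, so that elements of level $\nu$ have degrees between $1$
and $\nu$. On each of them $W$ will act by anticommuting derivations that
raise degrees by one and preserve levels. Give $\fg_j$ level $j$, and let $W$
act trivially on $\fg$.

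Suppose that $\fa^{\nu-1}$ has been defined, and let $X$ be its component of
level $\nu$. This is a graded $\ext W$-module of finite rank. It embeds into
the free $\ext W$-module $I=\Hom_K(\ext W,X)$, which is zero in degrees above
$\nu$. The image lies in the submodule $I_{\ge1}$. Choose a graded subspace
$C_\nu$ with $I_{\ge1}=X\oplus C_\nu$, give it level $\nu$, and form the free
product
\[
\fa^\nu=\fa^{\nu-1}*\mathbb L(C_\nu)\,,
\]
where $\mathbb L$ denotes the free Lie superalgebra. Lower levels are
unchanged, and the component of level $\nu$ is $I_{\ge1}$. The actions of
$w\in W$ on $\fa^{\nu-1}$ and on $I_{\ge1}$ extend to a unique derivation of
$\fa^\nu$. These derivations anticommute, because they do so on generators.

Set $\fa=\fa^m=\fg*\mathbb L(C)$, where $C=\bigoplus_\nu C_\nu$, and
$L=W\ltimes\fa$, with $W$ in level $0$. Let $\overline K$ be an algebraic
closure of $K$. Multiplication by a non-zero $w\in W\otimes_K\overline K$ is
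exact on free modules over $\ext W\otimes_K\overline K$. Therefore:
\begin{equation}
\label{eq:fiber}
\text{in levels $\le m$ the homology of $(\fa\otimes_K\overline K,w)$ is
concentrated in degree $1$.}
\end{equation}

We claim that $\HH_i(\CE(L))=0$ for $i>0$. With $P=\Sym(W^*)$ one has
$\CE(L)=P\otimes_K\CE(\fa)$, and the differential is $P$-linear. The component
of level $0$ is $P$. For $\nu\ge1$ the component $D$ of level $\nu$ is a
complex of finite free $P$-modules, in homological degrees $0,\dots,\nu-1$.

Assume $\nu>m$. The complex $k\otimes_PD$ computes the part of level $\nu$ in
$\HH^*(\fa)=\HH^*(\fg)\oplus C^*$, which is zero. By Nakayama's Lemma $D$ is
exact.

Assume $\nu\le m$. The fiber of $D$ at a non-zero point
$w\in W\otimes_K\overline K$ is the component of level $\nu$ in the
Chevalley--Eilenberg algebra of the DG Lie superalgebra
$(\fa\otimes_K\overline K,w)$. Filter it by word length. In characteristic
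zero, homology commutes with symmetric powers, so the associated graded
complex has as homology the free graded-commutative algebra on the dual of
$\HH(\fa\otimes_K\overline K,w)$, taken in level $\nu$. By \eqref{eq:fiber}
this lies in homological degree $0$. Hence $\HH_i(D)$ has finite length for
$i>0$. The length of $D$ is less than $m=\operatorname{depth}P$, so the
Acyclicity Lemma \cite[1.8]{PS} gives $\HH_i(D)=0$ for $i>0$. The claim is
proved.

By \ref{ch:ce} the algebra $R=\HH_0(\CE(L))$ is Koszul, and its Betti table is
given by the cohomology of $L_{\ge2}=\fa_{\ge2}$. The enveloping algebra of
$\fa/\fa_{\ge2}$ is $\ext(\fa_1)$. For $p\ge2$ we obtain
\[
\HH_p(\fa_{\ge2})\cong\HH_p(\fa;\ext(\fa_1))\cong\HH_p(\fg;\ext(\fa_1))
\cong\HH_p(\fg)\otimes_K\ext(\fa_1)\,.
\]
The first isomorphism is Shapiro's Lemma. The second comes from the
Mayer--Vietoris sequence of $\fg*\mathbb L(C)$. The third holds because
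$\fg\subseteq\fa_{\ge2}$ acts trivially. Now set $Z=\fa_1^*$ and use
\eqref{eq:lie}. As $L_{\ge2}\ne0$, the ring $R$ is not a polynomial ring, so
$\reg_1R=1$, and the formula for $\reg_iR$ follows.
\end{proof}

\begin{corollary}
\label{cor:nilpotent}
For each $d\ge3$ there is a Koszul algebra $R$ with $\reg_{2d-3}R=1$ and
$\reg_{2d-1}R\ge3$.
\end{corollary}

\begin{proof}
Let $\mathfrak f$ be the free Lie algebra on $g$ generators of degree $2$, and
set $f_l=\rank_K\mathfrak f_{2l}$. Apply the theorem to
$\fg=\mathfrak f/\mathfrak f_{\ge2d}$, which is admissible because it is even
and of finite rank.

One has $\HH^2(\fg)_j=0$ for $j<2d$. By Theorem \ref{thm:ineq} partial
regularities increase in steps of at most one, so $\reg_{2d-3}R=1$. The Euler
characteristic of $\fg$ is
\[
\sum_{p,l}(-1)^p\rank_K\HH^p(\fg)_{2l}\,s^l=\prod_{l<d}(1-s^l)^{f_l}
=(1-gs)\prod_{l\ge d}(1-s^l)^{-f_l}\,.
\]
The coefficient of $s^{d+1}$ is $f_{d+1}-gf_d$. It is negative for $g\gg0$,
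since $f_l\sim g^l/l$ by Witt's formula. As $\HH^1(\fg)$ lies in degree $2$,
we get $\HH^p(\fg)_{2d+2}\ne0$ for some odd $p\ge3$. Thus $\reg_{2d-1}R\ge3$.
\end{proof}

\section{Gorenstein algebras}
\label{sec:gor}

The field $K$ is again arbitrary. Our goal is the following result.

\begin{theorem}
\label{thm:gor}
Let $R$ be a Koszul algebra that is not a polynomial ring, and let $m\ge1$.
There is an Artinian Gorenstein Koszul algebra $G$ with
\[
t_i(G)=i+\reg_iR\quad\text{for}\quad0\le i\le m\,.
\]
\end{theorem}

We take the Segre product of $R$ with a suitable Artinian algebra, and then
the trivial extension by the canonical module. The second step is the device
used in \cite{MSS,MS,DV} to produce quadratic Gorenstein rings. The first is
analyzed with kernel bundles, in the manner of \cite{EL}.

\begin{chunk}
\label{ch:segre}
Write $M\circ N=\bigoplus_pM_p\otimes_KN_p$ for Segre products. We use these
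facts.
\begin{enumerate}[\quad\rm(a)]
\item Koszulness is preserved by Segre products, by Veronese subrings, and by
factoring out regular sequences of linear forms; see \cite{BF}.
\item If $X$ is a polynomial ring and $0\le\epsilon<d$, then
$\bigoplus_pX_{pd+\epsilon}$ has a linear resolution over
$\bigoplus_pX_{pd}$; see \cite{ABH}.
\item If modules $M$ and $N$ over Koszul algebras are generated in degrees $i$
and $j$ and have linear resolutions, and $M\circ N\ne0$, then $M\circ N$ has a
linear resolution starting in degree $\max\{i,j\}$; see \cite[6.5]{CHTV}.
\item If $A$ is Koszul and the $A$-module $M$ has a linear resolution starting
in degree $1$, then $A\ltimes M$ is Koszul; see \cite{Gu} and \cite[2.13]{DV}.
\end{enumerate}
\end{chunk}

\begin{chunk}
\label{ch:gamma}
Set $n=2m+1$, and fix a multiple $d$ of $n$ with $d\ge n(m+n+1)$. Put
$X=K[x_1,\dots,x_n]$ and $\overline X=X/(x_1^d,\dots,x_n^d)$, and define
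\[
\Gamma=\bigoplus_{p\ge0}\overline X_{pd}\quad\text{and}\quad
\Omega=\bigoplus_{p\ge0}\overline X_{pd+d-n}\,.
\]
The sequence $x_1^d,\dots,x_n^d$ is regular on every Veronese module of $X$.
So by (a) and (b) the algebra $\Gamma$ is Koszul, and $\Omega$ has a linear
resolution over it starting in degree $0$. As $\overline X$ is Gorenstein with
socle in degree $nd-n$, one has $\Gamma_{\ge n}=0$ and
$\Omega\cong\Gamma^\vee(1-n)$. The element
$\gamma=(x_1\cdots x_n)^{d/n}\in X_d$ satisfies $\gamma^j\ne0$ in $\Gamma$ for
$j<n$.

Set $V=R_1$ and $S=\Sym(V\otimes_KX_d)$. The ring $S$ maps onto
$R\circ\Gamma$.
\end{chunk}

\begin{lemma}
\label{lem:segre}
If $M$ is an $R$-module with $M_{<0}=0$, then for $i\le m$ one has
\[
\reg_i(M\circ\Gamma)\le\max\{1,\reg_iM\}\quad\text{and}\quad
\reg_i(M\circ\Omega)\le\max\{0,\reg_iM\}\,.
\]
\end{lemma}

\begin{proof}
For $\epsilon\in\{0,d-n\}$ set $B^\epsilon=\bigoplus_{p\ge0}X_{pd+\epsilon}$.
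We first prove the inequalities with $B^0$ and $B^{d-n}$ in place of $\Gamma$
and $\Omega$.

On $\mathbb P^{n-1}=\operatorname{Proj}X$ consider the exact sequence of vector
bundles
\[
0\to\cE\to V\otimes X_d\otimes\cO\to V\otimes\cO(d)\to0\,.
\]
The bundle $\cE$ is $1$-regular, so it has a resolution by direct sums of
bundles $\cO(-l)$ with $1\le l\le n$. Pass to the associated simplicial
resolution and apply $\ext^u$ termwise, as in \cite{DP}. The augmentation is
locally a homotopy equivalence, so the result is a resolution of $\ext^u\cE$
by sums of bundles $\cO(-l)$ with $l\le un$. Therefore
\begin{equation}
\label{eq:van1}
\HH^t\big((\ext^u\cE)(l)\big)=0\quad\text{for }t\ge1,\ u\le m+n,\ l\ge d-n\,.
\end{equation}
The quotient of $\ext^u(V\otimes X_d)\otimes\cO$ by $\ext^u\cE$ is filtered by
the bundles $(\ext^{u-h}\cE)(hd)\otimes\ext^hV$ with $h\ge1$. Hence
\eqref{eq:van1} implies
\begin{equation}
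\label{eq:van2}
\HH^t(\ext^u\cE)=0\quad\text{for }t\ge2,\ u\le m+n\,.
\end{equation}

The component of degree $j$ in the Koszul complex of the $S$-module
$M\circ B^\epsilon$ consists of the global sections of a complex of sheaves
with $i$th term
\[
\ext^i(V\otimes X_d)\otimes M_{j-i}\otimes\cO((j-i)d+\epsilon)\,.
\]
These terms have no higher cohomology. The differential annihilates $\cE$, so
the powers of the ideal generated by $\cE$ in the exterior algebra filter the
complex. The $u$th subquotient is the tensor product of
$(\ext^u\cE)((j-u)d+\epsilon)$ with the component of degree $j-u$ in the
Koszul complex of $M$ on $V$, shifted by $u$. It follows that
$\Tor_i^S(M\circ B^\epsilon,k)_j$ is a subquotient of
\[
\bigoplus_{u+h-t=i}\HH^t\big((\ext^u\cE)((j-u)d+\epsilon)\big)
\otimes\Tor_h^{\wt R}(M,k)_{j-u}\,.
\]
Consider a non-zero summand with $i\le m$. Then $j-u\ge h\ge0$ and
$u\le i+t<m+n$. If the twist $(j-u)d+\epsilon$ is positive, then it is at
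least $d-n$, so $t=0$ by \eqref{eq:van1}. In that case $h\le i$ and
$j-i=(j-u)-h\le\reg_iM$. Otherwise $\epsilon=0$, $j=u$, and $h=0$, so
$j-i=t\le1$ by \eqref{eq:van2}. This proves the inequalities for $B^\epsilon$.

The Koszul complex on $x_1^d,\dots,x_n^d$ yields a resolution of
$M\circ\Gamma$, for $\epsilon=0$, and of $M\circ\Omega$, for $\epsilon=d-n$.
Its $s$th term is a direct sum of copies of
$(M_{\ge s}(s)\circ B^\epsilon)(-s)$. So the partial regularity in question is
at most $\max_{s\le i}\reg_{i-s}(M_{\ge s}(s)\circ B^\epsilon)$. The exact
sequence $0\to M_{\ge s}\to M\to M/M_{\ge s}\to0$ gives
$\reg_h(M_{\ge s}(s))\le\max\{0,\reg_hM\}$ for every $h$. It remains to apply
the first part of the proof to the modules $M_{\ge s}(s)$.
\end{proof}

\begin{lemma}
\label{lem:artin}
The algebra $A=R\circ\Gamma$ is Artinian and Koszul, and $\reg_iA=\reg_iR$ for
$i\le m$.
\end{lemma}

\begin{proof}
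The first assertion comes from \ref{ch:segre}(a). As $\reg_1R=1$, Lemma
\ref{lem:segre} gives $\reg_iA\le\reg_iR$. In each internal degree $j$ there
are morphisms of Koszul complexes
\[
\ext^iV\otimes R_{j-i}\to\ext^i(V\otimes X_d)\otimes R_{j-i}\otimes\Gamma_{j-i}
\to\ext^iV\otimes R_{j-i}\otimes\Gamma_j\,.
\]
The first is induced by $v\mapsto v\otimes\gamma$. The second multiplies
together all the factors coming from $X$. Their composition is
$z\mapsto z\otimes\gamma^j$, which is split injective for $j<n$. Thus
$\Tor_i^{\wt R}(R,k)_j$ embeds into $\Tor_i^S(A,k)_j$ for $j\le2m$. Since
$t_i(R)\le2i$ by Corollary \ref{cor:slope}, we get $\reg_iA\ge\reg_iR$ for
$i\le m$.
\end{proof}

\begin{proof}[Proof of Theorem \emph{\ref{thm:gor}}]
Adjoining indeterminates to $R$ changes neither its Betti numbers nor the
Koszul property, so we may assume $\operatorname{depth}R\ge n$. Set
\[
A=R\circ\Gamma\,,\qquad M=(R/R_{\ge n})^\vee(1-n)\,,\qquad
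\omega=M\circ\Omega\cong A^\vee(1-n)\,.
\]

Let $T$ be either $R$ or $\wt R$. For $i<n$ one has $\Ext^i_T(k,R)=0$, so
$\Ext^i_T(k,R/R_{\ge n})$ embeds into $\Ext_T^{i+1}(k,R_{\ge n})$. As $k$ has
a linear resolution over $T$, the first space vanishes in degrees above
$n-1-i$, and the second in degrees below $n-1-i$. By duality,
\begin{equation}
\label{eq:linear}
\Tor_i^T(M,k)_j=0\quad\text{for }i<n\text{ and }j\ne i\,.
\end{equation}

Let $F$ be the minimal free resolution of $M$ over $R$. Then $F\circ\Omega$
resolves $\omega$. For $i\ge n$ one has $F_i\circ\Omega=0$, because $F_i$ is
generated in degrees $\ge i$ and $\Omega_{\ge n}=0$. For $i<n$ the module
$F_i\circ\Omega$ is a sum of copies of $R(-i)\circ\Omega$ by
\eqref{eq:linear}, so it has a linear resolution over $A$ starting in degree
$i$, by \ref{ch:segre}(c). It follows that $\omega$ has a linear resolution
over $A$ starting in degree $0$.

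Set $G=A\ltimes\omega(-1)$. This algebra is standard graded and Artinian. It
is Gorenstein by \cite[3.3.6]{BH}, and Koszul by \ref{ch:segre}(d).

Let $1\le i\le m$. As $A$ is an algebra retract of $G$, its Koszul complex is a
retract of that of $G$, so $\reg_iG\ge\reg_iA$. On the other hand,
\eqref{eq:linear} with $T=\wt R$ and Lemma \ref{lem:segre} give
$\reg_i\omega\le0$. Since $G=A\oplus\omega(-1)$ as an $S$-module,
\eqref{eq:ss} yields $\reg_iG\le\max\{\reg_iA,1\}$. Lemma \ref{lem:artin} now
shows $\reg_iG=\reg_iR$. Finally, $\pd_{\wt G}G=\rank_KG_1\ge n>m$, so
\eqref{eq:cm} applies.
\end{proof}

\section{Maximal shifts of Koszul algebras}
\label{sec:koszul}

We now combine the preceding results, and then record what they leave open.

\begin{proof}[Proof of Main Theorem]
Part (1) is Theorem \ref{thm:ineq}. In the other parts we apply it with
$Q=\wt R$ and $c=1$, so that $r_i=\reg_iR$.

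(2) The inequality follows from (1) and \eqref{eq:cm}. By Theorem
\ref{thm:gor} with $m=a+b$, equality is attained as soon as some Koszul
algebra $R$ satisfies
\[
\reg_aR=\reg_bR=1\quad\text{and}\quad\reg_{a+b}R\ge3\,.
\]
For $a=b\ge3$ take $R=R(e_1,e_2,e_3)$ with $e_1=\lfloor(a+1)/2\rfloor$ and
$e_2=e_3=\lceil(a+1)/2\rceil$. Then $e_1+e_2>a$ and $e_1+e_2+e_3\le2a$, so
Theorem \ref{thm:explicit} applies. For $a\ge b\ge3$ in characteristic $0$,
choose $d$ with $2d-3\in\{a,a+1\}$. Then $2d-1\le a+b$, so Corollary
\ref{cor:nilpotent} applies.

(3) Condition $N_q$ gives $r_l\le1$ for $l\le q$, and $r_0=0$. The inequality
is thus a case of Corollary \ref{cor:slope}. Suppose $q=2e-1$, and let $i$ be
a positive multiple of $2e$. Take $R=R(e,\dots,e)$ with $i/e$ entries. Theorem
\ref{thm:explicit} gives $\reg_qR=1$ and $\reg_iR=2i/(q+1)$. Now use Theorem
\ref{thm:gor} with $m=i$.

(4) Evidently (ii) implies (i), and (iii) implies (ii) by Theorems
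\ref{thm:lie} and \ref{thm:gor}. Assume that $R$ satisfies (i), and let
$\CE(L)$ be its minimal model, as in \ref{ch:ce}. By \eqref{eq:lie} the Lie
superalgebra $\fg=L_{\ge2}$ is admissible and $\rho_i(\fg)=\reg_iR$ for
$i\ge1$. Formula \eqref{eq:cm} gives (iii).
\end{proof}

\begin{example}
\label{ex:42}
Over any field, the Koszul algebra $R=R(2,2,2)$ has embedding dimension
$6+3+12+21=42$. Theorem \ref{thm:explicit} shows that
$(\reg_1R,\dots,\reg_6R)=(1,1,1,2,2,3)$. Therefore
\[
t_6(R)=9>8=t_3(R)+t_3(R)\,.
\]
The offending syzygy is the class of the Koszul cycle
$u_1u_2u_3\otimes y_1\wedge\dots\wedge y_6$, where $Y=\{y_1,\dots,y_6\}$.
\end{example}

Part (1) of the Main Theorem needs no hypothesis on depth. We do use the
Cohen--Macaulay property to pass from $\reg_iR$ to $t_i(R)$, and we have not
been able to remove it.

\begin{question}
Does $t_{a+b}(R)\le t_a(R)+t_b(R)+1$ hold for every Koszul algebra $R$, when
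$a+b\le\pd_{\wt R}R$?
\end{question}

For odd $q$ the algebras $R(e,\dots,e)$ with $2e=q+1$ come within $1$ of the
bound in part (3) for every $i$. So $2/(q+1)$ is the optimal growth rate of
$t_i(R)-i$ under $N_q$. For even $q$, taking $2e=q+2$ only shows that the
optimal rate lies between $2/(q+2)$ and $2/(q+1)$. In characteristic $0$,
Theorem \ref{thm:lie} and \eqref{eq:lie} turn its determination into a problem
about the cohomology of Lie superalgebras.

\begin{question}
What is the optimal rate when $q$ is even?
\end{question}

\begin{thebibliography}{99}

\bibitem{ABHMW}
K.~Adiprasito, A.~Bj\"orner, J.~Hakavuori, M.~Margaritis, V.~Welker,
\emph{Subadditivity of shifts, Eilenberg--Zilber shuffle products and homology
of lattices}, arXiv:2404.16643.

\bibitem{ABH}
A.~Aramova, \c S.~B\u arc\u anescu, J.~Herzog, \emph{On the rate of relative
Veronese submodules}, Rev. Roumaine Math. Pures Appl. \textbf{40} (1995),
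243--251.

\bibitem{Av}
L.~L.~Avramov, \emph{Infinite free resolutions}, Six lectures on commutative
algebra, Progr. Math. \textbf{166}, Birkh\"auser, 1998, 1--118.

\bibitem{ACI1}
L.~L.~Avramov, A.~Conca, S.~B.~Iyengar, \emph{Free resolutions over commutative
Koszul algebras}, Math. Res. Lett. \textbf{17} (2010), 197--210.

\bibitem{ACI2}
L.~L.~Avramov, A.~Conca, S.~B.~Iyengar, \emph{Subadditivity of syzygies of
Koszul algebras}, Math. Ann. \textbf{361} (2015), 511--534.

\bibitem{BF}
J.~Backelin, R.~Fr\"oberg, \emph{Koszul algebras, Veronese subrings and rings
with linear resolutions}, Rev. Roumaine Math. Pures Appl. \textbf{30} (1985),
85--97.

\bibitem{Bl}
S.~Blumer, \emph{Koszul Lie algebras and their subalgebras}, arXiv:2412.08295.

\bibitem{BH}
W.~Bruns, J.~Herzog, \emph{Cohen--Macaulay rings}, revised ed., Cambridge Univ.
Press, 1998.

\bibitem{CHTV}
A.~Conca, J.~Herzog, N.~V.~Trung, G.~Valla, \emph{Diagonal subalgebras of
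bigraded algebras and embeddings of blow-ups of projective spaces}, Amer. J.
Math. \textbf{119} (1997), 859--901.

\bibitem{DV}
A.~D'Al\`i, L.~Venturello, \emph{Koszul Gorenstein algebras from
Cohen--Macaulay simplicial complexes}, arXiv:2106.05051.

\bibitem{SHS}
W.~A.~da Silva, S.~H.~Hassanzadeh, A.~Simis, \emph{Bounds for the degree and
Betti sequences along a graded resolution}, arXiv:2201.09994.

\bibitem{DP}
A.~Dold, D.~Puppe, \emph{Homologie nicht-additiver Funktoren. Anwendungen},
Ann. Inst. Fourier \textbf{11} (1961), 201--312.

\bibitem{EL}
L.~Ein, R.~Lazarsfeld, \emph{Syzygies and Koszul cohomology of smooth
projective varieties of arbitrary dimension}, Invent. Math. \textbf{111}
(1993), 51--67.

\bibitem{EHU}
D.~Eisenbud, C.~Huneke, B.~Ulrich, \emph{The regularity of Tor and graded Betti
numbers}, Amer. J. Math. \textbf{128} (2006), 573--605.

\bibitem{Gu}
T.~H.~Gulliksen, \emph{Massey operations and the Poincar\'e series of certain
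local rings}, J. Algebra \textbf{22} (1972), 223--232.

\bibitem{MSS}
M.~Mastroeni, H.~Schenck, M.~Stillman, \emph{Quadratic Gorenstein rings and the
Koszul property I}, arXiv:1903.08265.

\bibitem{MS}
J.~McCullough, A.~Seceleanu, \emph{Quadratic Gorenstein algebras with many
surprising properties}, arXiv:2004.10237.

\bibitem{PS}
C.~Peskine, L.~Szpiro, \emph{Dimension projective finie et cohomologie locale},
Publ. Math. IH\'ES \textbf{42} (1973), 47--119.

\bibitem{PP}
A.~Polishchuk, L.~Positselski, \emph{Quadratic algebras}, Univ. Lecture Ser.
\textbf{37}, Amer. Math. Soc., 2005.

\end{thebibliography}

\end{document}
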